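\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title[Non-commutative positivity for all mutation sequences]{Non-commutative Laurent positivity for all mutation sequences in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero and let $\Gamma$ be the free group on $x$ and $y$. The elements of the group ring $k\Gamma$ are the non-commutative Laurent polynomials. They lie in the free skew field $K=k(x,y)$. Every nonzero $P\in k[z]$ determines an automorphism of $K$,
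\[
F_P:\left\{\begin{array}{l}x\mapsto xyx^{-1}\\ y\mapsto P(y)x^{-1}.\end{array}\right.
\]
Kontsevich conjectured that, for $P_i=1+z^{r_i}$, all iterates of $F_{P_2}\circ F_{P_1}$ send $x$ and $y$ to Laurent polynomials with non-negative integer coefficients. Lee and Schiffler \cite{LS1} proved this for $r_1=r_2$, and Rupel \cite{R1} proved it in general.

Each primitive vector $v\in\ZZ^2$ gives an automorphism $M_{v,P}$ of $K$ that lifts the commutative mutation $z^w\mapsto z^wP(z^v)^{\det(v,w)}$. A \emph{seed} is a finite list of pairs $(v_i,P_i)$, and it can be mutated at any of its entries, in any order. Kontsevich's iteration comes from a seed with two entries whose vectors form a basis of $\ZZ^2$. We prove positivity for every seed and every sequence of mutations. The definitions are in Section \ref{sec:main}; for $P_i=1+z^{r_i}$, ``positive'' means having coefficients in $\ZZ_{\ge0}$.

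\begin{thm}\label{A}
Let $s$ be a seed and let $g\in\Gamma$. If $g$ remains a Laurent polynomial after each single mutation of $s$, then every sequence of mutations sends $g$ to a positive Laurent polynomial.
\end{thm}

The hypothesis is plainly necessary. The proof gives a subtraction-free formula for these Laurent polynomials, and the same formula produces a basis. Let $U(s)\subset k\Gamma$ be the algebra of those elements that remain Laurent after every sequence of mutations.

\begin{thm}\label{B}
Suppose that $s$ can be mutated to a seed whose vectors lie in an open half-plane. Then $U(s)$ has a basis $(X_g)_{g\in\Gamma}$ whose members are positive and remain positive after every sequence of mutations. The basis contains every element of $\Gamma\cap U(s)$, and mutations carry it, up to scalars, to the corresponding basis of the mutated seed.
\end{thm}

For commuting variables, positivity is known for cluster algebras of any rank by \cite{LS2,GHKK}, and for general exchange polynomials by \cite{BLM}. For skew-symmetric quantum cluster algebras it is due to Davison \cite{D}.

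For free variables, Laurentness in Kontsevich's setting was shown by Usnich \cite{U} and by Berenstein and Retakh \cite{BR}, and positivity for $r_1r_2=4$ by Di Francesco and Kedem \cite{DK}. The strongest earlier result we know is that of Rupel \cite{R2}, who allows any two monic polynomials with constant term $1$. All of these papers concern seeds with two entries. Seeds in $\ZZ^2$ are studied in \cite{GHK}, and non-abelian mutation along curves on a surface appears in \cite{STW}. As far as we know, the Laurent property in Theorem \ref{A} is already new for three entries, and Theorem \ref{B} is new for two.

In place of Dyck paths we use a superadditive function $\rho$ on $\Gamma$ that is preserved by mutations. It lets us discard terms from a product without disturbing either positivity or mutation. Up to normalization, $\rho$ is a weight of the kind that \v{S}uni\'c \cite{Su} used to order free groups. The idea of obtaining basis elements as leading parts of products is modelled on the triangular bases of \cite{BZ}. The finiteness argument for Theorem \ref{B} adapts one of Qin \cite{Q}.

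\section{Main Result}\label{sec:main}

Fix a subsemiring $S\subset k$, containing $0$ and $1$, in which $a+b=0$ forces $a=b=0$. A Laurent polynomial is \emph{positive} if its coefficients lie in $S$. An \emph{exchange polynomial} is a nonconstant $P\in S[z]$ with $P(0)=1$ whose leading coefficient $p$ is invertible in $S$. If $P$ has degree $r$, we put $\bar P(z)=p^{-1}z^rP(1/z)$. For instance, one may take $S=\ZZ_{\ge0}$ and monic polynomials. One may also take all nonconstant coefficients to be indeterminates, and let $S$ be generated by them and the inverses of the leading ones.

We write $C=xyx^{-1}y^{-1}$, and $\deg:\Gamma\to\ZZ^2$ for the abelianization map.

\begin{defn}
A \emph{direction} is a primitive vector of $\ZZ^2$ together with a choice of its argument in $\RR$. Directions are ordered by their arguments. We use the same letter for a direction and for its vector, and we write $w^\pm$ for $w$ rotated by $\pm\pi$.

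A \emph{Farey pair} is a pair of directions $(u,v)$ with $u<v<u^+$ and $\det(u,v)=1$. For $m\in\ZZ$ we then regard $u+mv$ as a direction between $v^-$ and $v$, and $v+mu$ as a direction between $u$ and $u^+$. These are the \emph{lower neighbors} of $v$ and the \emph{upper neighbors} of $u$, respectively.
\end{defn}

\begin{defn}\label{de}
Let $(e_w)$ be the family of elements of $\Gamma$, indexed by the directions, with
\[
e_{(0,1)}=y,\qquad e_{(-1,0)}=x^{-1},\qquad e_ue_v=e_{u+v}\ \text{ for all Farey pairs }(u,v),
\]
where the first two directions have arguments $\pi/2$ and $\pi$. The \emph{normal form} of $g\in\Gamma$ is its expression
\begin{equation}\label{nf}
g=e_{w_1}\cdots e_{w_\ell}\,C^m\qquad(\ell\ge0,\ m\in\ZZ)
\end{equation}
in which, for each $i$, either $w_{i+1}\le w_i$ or $w_{i+1}\ge w_i^{++}$.
\end{defn}

Lemma \ref{words} shows that the family and the normal form exist and are unique, and that $(e_u,e_v)$ is a basis of $\Gamma$ for each Farey pair. For $\pi/2\le\arg w\le\pi$, the element $e_w$ is a Christoffel word in $y$ and $x^{-1}$.

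\begin{defn}\label{dM}
For a direction $v$ with upper neighbor $n$, let $M_{v,P}$ be the automorphism of $K$ with
\[
e_v\mapsto e_v,\qquad e_n\mapsto P(e_v)\,e_n .
\]
It depends only on $P$ and on the vector $v$, and it fixes $C$ (Lemma \ref{Mform}).
\end{defn}

\begin{defn}\label{dseed}
A \emph{seed} $s$ is a finite list of pairs $(v_i,P_i)$, each consisting of a primitive vector and an exchange polynomial. Repetitions are allowed. Let $(v,P)$ be one entry, with $P$ of degree $r$ and leading coefficient $p$, and put
\[
d(w)=\max(\det(v,w),0),\qquad \mu(w)=w+r\,d(w)\,v .
\]
The \emph{mutation} $s'$ of $s$ at this entry replaces it by $(-v,\bar P)$, and replaces every other entry $(v_i,P_i)$ by $\bigl(\mu(v_i),P_i(p^{d(v_i)}z)\bigr)$. This mutation acts on $K$ by $M=M_{v,P}$. A sequence of mutations acts by the composite of these automorphisms, the first one being applied first.

A seed is \emph{acyclic} if its vectors lie in an open half-plane. It is \emph{mutation-acyclic} if some sequence of mutations makes it acyclic.
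\end{defn}

Mutating twice at the same entry moves the vectors by an element of $SL_2(\ZZ)$. Hence a mutation of a mutation-acyclic seed is mutation-acyclic.

We lift $\mu$ to the increasing bijection of the directions that fixes those with vector $\pm v$. Applying it to each $w_i$ in \eqref{nf} gives another normal form. This defines a permutation $\mu$ of $\Gamma$.

\begin{defn}\label{drho}
For a reduced word $g$ in a basis $(a,b)$ of $\Gamma$, let
\[
\rho_{a,b}(g)=\#(ab^{-1})-\#(b^{-1}a)-[\,g\text{ ends in }a^{-1}\text{ or }b^{-1}\,].
\]
Here $\#$ counts the occurrences of a two-letter subword of $g$, and a bracket is $1$ if its statement holds and $0$ otherwise. Put $\rho=\rho_{y,x^{-1}}$. Define a bilinear product on $k\Gamma$ by
\[
g*h=\begin{cases}gh&\text{if }\rho(gh)=\rho(g)+\rho(h),\\ 0&\text{otherwise.}\end{cases}
\]
\end{defn}

This product is associative (Lemma \ref{star}), and it clearly preserves positivity.

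\begin{defn}\label{dX}
Fix a seed $s$. For a direction $t$, let $P_t$ be the product of those $P_i$ for which $v_i$ is the vector of $t$. We call $t$ a \emph{ray} if $P_t\ne1$. A \emph{chain} from $w$ to $u\ge w$ is a sequence $w=t_0<\dots<t_N=u$ that contains all rays in $[w,u]$ and whose consecutive members form Farey pairs.

Start from $X_u^u=e_u$ and descend the chain. For consecutive members $n<t$, put
\begin{equation}\label{rec}
X_n^u=e_{n-mt}*(X_t^u)^{m}*P_t(X_t^u)\qquad(m\gg0),
\end{equation}
where all powers are taken with respect to $*$.
\end{defn}

By Lemma \ref{chain}, the positive Laurent polynomial $X_w^u$ depends neither on the chain nor on the large integers $m$. A prime will indicate an object attached to $s'$.

\begin{thm}\label{main}
Let $s$ be a mutation-acyclic seed.
\begin{enumerate}
\item[(a)] For each direction $w$, the element $X_w^u$ has the same value $X_w$ for all large $u$. If $\det(v_i,w)\ge0$ for all $i$, then $X_w=e_w$.
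\item[(b)] For every mutation of $s$ we have $M(X_w)=p^{d(w)}X'_{\mu(w)}$.
\item[(c)] For $g$ with normal form \eqref{nf}, let $X_g$ be the ordinary product $X_{w_1}\cdots X_{w_\ell}\,C^m$. The $X_g$ form a basis of $U(s)$, and $M(X_g)$ is a power of $p$ times $X'_{\mu(g)}$.
\end{enumerate}
Moreover, the following holds for an arbitrary seed $s$.
\begin{enumerate}
\item[(d)] If $g\in\Gamma$ is not a power of $C$, and $M_{v_i,P_i}(g)\in k\Gamma$ for all $i$, then $s$ is mutation-acyclic and $X_g=g$.
\end{enumerate}
\end{thm}

\begin{cor}
Theorems \ref{A} and \ref{B} hold.
\end{cor}
\begin{proof}
Each $X_g$ is positive by construction. By (c), any sequence of mutations sends it to a unit of $S$ times a basis element of the new seed. Now apply (d), noting that the powers of $C$ are fixed by all mutations.
\end{proof}

\begin{rem}
Kontsevich's conjecture and the positivity theorem of \cite{R2} are special cases. The automorphism $R$ with $x\mapsto xyx^{-1}$ and $y\mapsto x^{-1}$ rotates the index of every $e_w$ by $\pi/2$, and $F_P=M_{(0,1),P}\circ R=R\circ M_{(1,0),P}$. Mutate the seed $\bigl(((1,0),P_1),((0,-1),P_2)\bigr)$ alternately at its two entries. After $j$ steps the resulting automorphism is $R^{-j}\circ F_{Q_j}\circ\dots\circ F_{Q_1}$, where
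\[
(Q_1,Q_2,\dots)=(P_1,P_2,\bar P_1,\bar P_2,P_1,\dots).
\]
By (a), both $y=e_{(0,1)}$ and $x=Ce_{(1,0)}$ lie in $U(s)$.
\end{rem}

\begin{exmp}
In the seed of the remark, take $P_1=P_2=P=1+z^2$. With arguments in $[0,2\pi)$, the recursion gives
\[
X_{(0,-1)}=x(1+x^2)y^{-1}x^{-1},\qquad Z:=X_{(-1,1)}=yx^{-1}+(1+x^2)y^{-1}x^{-1},
\]
and $F_P^{\,j}(y)=X_{(-j,j+1)}=y*Z*\dots*Z$ with $j$ factors $Z$. For $j=1$, the word $yx^2y^{-1}x^{-1}$ has $\rho=1$ and is discarded, which leaves $(1+y^2)x^{-1}$.

Next take a seed with vectors $(1,0),(1,1),(0,1)$ and any three exchange polynomials. Theorem \ref{A} applies to $x^{-1}$. Mutation at the second entry gives the vectors $(1,0),(-1,-1),(r,r+1)$, which lie in no half-plane. The theorem covers this seed and all of its further mutations.
\end{exmp}

\begin{rem}
We do not determine $U(s)$ when $s$ is not mutation-acyclic. We make no claim about the structure constants of the basis, or about its relation to commutative theta functions.
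\end{rem}

\section{Proofs}

We state six lemmas, derive Theorem \ref{main} from them, and then prove the lemmas. The central one is Lemma \ref{mut}.

For a primitive vector $v$ and an element $g$ with normal form \eqref{nf}, put
\[
\nu_v(g)=\sum_i\max(\det(w_i,v),0).
\]

\begin{lem}\label{words}
The family $(e_w)$ and the normal forms exist and are unique. Each Farey pair gives a basis $(e_u,e_v)$ of $\Gamma$, and $e_{w^-}e_w=C^{-1}$ for all $w$. If $g$ is written in any way as a product of elements $e_w$ and $C^{\pm1}$, then the sum of $\max(\det(w,v),0)$ over the factors $e_w$ is at least $\nu_v(g)$.
\end{lem}

\begin{lem}\label{Mform}
Let $M=M_{v,P}$, and let $c$ be any direction with vector $\pm v$. Then $M$ fixes $e_c$ and $C$. For each upper neighbor $n$ of $c$,
\[
M(e_n)=\begin{cases}P(e_c)\,e_n&\text{if $c$ has vector $v$,}\\ p^{-1}\bar P(e_c)^{-1}e_{n+rc}&\text{if $c$ has vector $-v$.}\end{cases}
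\]
If $c$ has vector $v$ and $n$ is a lower neighbor of $c$, then $M(e_n)=e_nP(e_c)^{-1}$.
\end{lem}

Given $v$, choose a linear form $h:\ZZ^2\to\ZZ$ with $h(v)=1$, and call $h(\deg g)$ the \emph{height} of $g$. Let $\widehat{k\Gamma}$ be the ring of formal series that have only finitely many terms above any given height. Choose a bi-invariant order on $\Gamma$ in which all elements of negative height exceed $1$. By Lewin's theorem \cite{Le}, the skew field generated by $k\Gamma$ in the Malcev--Neumann series field of any bi-invariant order is $K$. This series field contains $\widehat{k\Gamma}$. Expanding $P(e_v)^{-1}$ in powers of $e_v^{-1}$, we see that $M(k\Gamma)\subset\widehat{k\Gamma}$. So identities for $M$ may be checked in $\widehat{k\Gamma}$, and $*$ extends to this ring.

\begin{lem}\label{star}
The product $*$ is associative. We have $e_n*e_t=e_{n+t}$ for Farey pairs $(n,t)$, and $e_{w^-}*e_w=0$ for all $w$. Moreover, $M(f*f')=M(f)*M(f')$ for $f,f'\in k\Gamma$.
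\end{lem}

\begin{lem}\label{chain}
For any seed, $X_w^u$ is well defined and has the following properties.
\begin{enumerate}
\item[(a)] If no ray lies strictly between $w$ and $w^+$, then $X_w^u=e_w$.
\item[(b)] If $w\le u\le u'$, then $X_w^{u'}-X_w^u$ is positive.
\item[(c)] Each word in $X_w^u-e_w$ has degree $w$ plus a nonempty sum of vectors $v_i$.
\end{enumerate}
\end{lem}

\begin{lem}\label{mut}
Let $s'$ be the mutation of an arbitrary seed $s$ at $(v,P)$. If $u$ has vector $\pm v$ and $w\le u$, then $M(X_w^u)=p^{d(w)}X'^{\,u}_{\mu(w)}$.
\end{lem}

\begin{lem}\label{rankone}
Let $M=M_{v,P}$, and suppose that $f$ and $M(f)$ both lie in $k\Gamma$.
\begin{enumerate}
\item[(a)] If $g$ is a word of minimal height in $f$, then $f$ contains a word of height at least $h(\deg g)+r\nu_v(g)$.
\item[(b)] The element $f$ is a finite linear combination of the $X_g$ attached to the one-entry seed $((v,P))$.
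\end{enumerate}
\end{lem}

The proof of Lemma \ref{rankone}(b) uses parts (a) and (b) of Theorem \ref{main}. Those two parts do not depend on Lemma \ref{rankone}.

\begin{proof}[Proof of Theorem \ref{main}]
(a), (b). The condition that $\det(v_i,w)\ge0$ for all $i$ says that no ray lies strictly between $w$ and $w^+$. So the last assertion of (a) is Lemma \ref{chain}(a).

If $s$ is acyclic, some direction $u_0\ge w$ satisfies this condition. Then $X^u_{u_0}=e_{u_0}$ for all $u\ge u_0$, and a chain through $u_0$ shows that $X_w^u=X_w^{u_0}$.

Now let $s'$ be a mutation of $s$. By Lemma \ref{chain}(b) and the assumption on $S$, the family $(X_w^u)_u$ is eventually constant as soon as it is eventually constant along the directions $u$ with vector $\pm v$. The same holds for $s'$. By Lemma \ref{mut}, eventual constancy therefore passes from $s$ to $s'$ and from $s'$ to $s$. This proves (a), and Lemma \ref{mut} then gives (b).

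(d). Lemma \ref{rankone}(a), applied to $f=g$, gives $\nu_{v_i}(g)=0$ for all $i$. Thus $\det(v_i,w_j)\ge0$ for all $i$ and all $w_j$ in the normal form of $g$, and there is at least one $w_j$. Mutate at every entry whose vector is $w_1$. This reverses those vectors and fixes the others, and the result is acyclic. Finally, $X_g=g$ by (a).

(c). The formula for $M(X_g)$ follows from (b), and it shows that $X_g\in U(s)$. A mutation maps $U(s)$ into $U(s')$, and it maps the family $(X_g)$ bijectively onto $(X'_g)$ up to scalars. It is therefore enough to prove that the $X_g$ form a basis when $s$ is acyclic.

Let $\sigma$ be the strictly convex cone spanned by the $v_i$. By Lemma \ref{chain}(c), all words of $X_g-g$ have degree in $\deg g+(\sigma\setminus\{0\})$. In particular the $X_g$ are linearly independent. Call a formal identity $f=\sum c_gX_g$ an \emph{expansion} if, for each $q\in\ZZ^2$, only finitely many $g$ with $c_g\neq0$ have degree in $q-\sigma$. By triangularity, every $f\in k\Gamma$ has exactly one expansion. Each $g$ occurring in it has degree in $D+\sigma$, where $D$ is the finite set of degrees of the words of $f$. We must show that the expansion of $f\in U(s)$ is finite.

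Let $v$ be the vector of $s$ with $\det(v,v_i)\le0$ for all $i$. Mutate successively at all entries with vector $v$. These vectors become $-v$ and the others do not change, so the new seed $s'$ is acyclic. The composite automorphism is $M=M_{v,P_v}$. Let $\mu$ denote the composite permutation of $\Gamma$.

Grade $k\Gamma$ by $\lambda(g)=\det(\deg g,v)$. Both $M$ and $\mu$ preserve $\lambda$, and $\lambda\ge0$ on the cones of $s$ and $s'$. In \eqref{rec}, the nonconstant terms of $P_t$ raise $\lambda$ unless $t$ has vector $v$. Hence the lowest $\lambda$-component of $X_g$ is the element $X_g$ of the seed $((v,P_v))$.

The lowest $\lambda$-component of $f$ has a Laurent image under $M$. By Lemma \ref{rankone}(b), we can cancel it by subtracting finitely many multiples of elements $X_g$. The remainder again lies in $U(s)$. Continuing, we obtain $f=\sum c_gX_g$ with finitely many terms below each value of $\lambda$. This is the expansion of $f$. Applying $M$ term by term gives the expansion of $M(f)$ for $s'$. So the words occurring in the expansion of $M(f)$ are the images under $\mu$ of those occurring in the expansion of $f$.

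Repeat this step until each original vector has been reversed once, which happens in clockwise order. The final seed has cone $-\sigma$. Let $\tilde g$ be the image of $g$ under all the permutations $\mu$ used. For each $q$, only finitely many $\tilde g$ with $c_g\ne0$ have degree in $q+\sigma$. On the other hand, each $\mu$ adds to the degree a non-negative multiple of a vector of $s$, so $\deg\tilde g\in D+\sigma$. As $D$ is finite, only finitely many $c_g$ are nonzero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{words}]
Let $Y$ be the metric completion of the universal cover of $\RR^2\setminus\ZZ^2$. It is a simply connected complex of unit squares in which the link of each vertex is a line. By the link condition \cite[Chapter II.5]{BH}, $Y$ is CAT(0). Thus geodesics in $Y$ are unique, and a path of straight segments joining vertices is a geodesic exactly when all its angles are at least $\pi$.

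The fundamental group of the punctured torus $(\RR^2\setminus\ZZ^2)/\ZZ^2$ acts on $Y$, transitively on the vertices. Fix a vertex $o$ and identify its link with $\RR$ by means of the argument. The stabilizer of $o$ is infinite cyclic and acts on the link by the multiples of $2\pi$. A direction $w$ determines a segment from $o$ to another vertex, with no vertex in its interior. Define $e_w$ as the unique group element that carries $o$ to the far end of this segment and carries the direction $w^+$ at $o$ to the direction pointing back along the segment.

For a Farey pair $(u,v)$, the triangle with corners $0,u,u+v$ contains no other lattice point, so it lifts to $Y$. At $e_uo$, turning clockwise through the angle of the triangle takes $u^+$ to $v$. At the third corner it takes $v^+$ to $(u+v)^+$. Hence $e_ue_v=e_{u+v}$.

The elements $e_{(0,1)}$ and $e_{(-1,0)}$ of Definition \ref{de} pair the opposite sides of the square at $o$ between the arguments $\pi$ and $3\pi/2$. They are therefore free generators, and we identify them with $y$ and $x^{-1}$. By the Euclidean algorithm, any two Farey pairs are connected by the moves
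\begin{equation}\label{moves}
(u,v)\to(u+v,v),\qquad (u,v)\to(u,u+v)
\end{equation}
and their inverses. (Three such steps give the quarter turn $(u,v)\to(v,u^+)$.) This proves that the family is unique and that each $(a,b)=(e_u,e_v)$ is a basis.

From $e_{v^-}a=e_{u-v}=ab^{-1}$ we get
\begin{equation}\label{comm}
e_{v^-}=ab^{-1}a^{-1},\qquad e_{v^-}e_v=ab^{-1}a^{-1}b .
\end{equation}
The last word is unchanged by $(a,b)\to(ab,b)$ and by $(a,b)\to(a,ab)$, and it equals $C^{-1}$ for $(y,x^{-1})$. The element $e_{v^-}e_v$ fixes $o$ and carries $v^+$ to $v^-$, so $C$ generates the stabilizer of $o$.

Paths of segments starting at $o$ correspond bijectively to sequences $w_1,\dots,w_\ell$. The path ends at $e_{w_1}\cdots e_{w_\ell}\,o$, and its angles are $|\arg w_i+\pi-\arg w_{i+1}|$. The condition in \eqref{nf} thus says that the path is the geodesic from $o$ to $go$. This gives existence and uniqueness of the normal form.

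Finally, the lines $\{q:\det(q,v)\in\frac12+\ZZ\}$ lift to geodesic lines that avoid the vertices, and each lift separates $Y$. A segment of direction $w$ crosses $|\det(w,v)|$ of these lifts, in the sense given by the sign of $\det(w,v)$. The geodesic from $o$ to $go$ meets each lift at most once. Any other path from $o$ to $go$ must therefore cross each of the same lifts at least once in the same sense. This is the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Mform}]
For a direction $c$ and a nonzero rational function $f$, let $M_{c,f}$ fix $e_c$ and send $e_n$ to $f(e_c)e_n$, where $n$ is an upper neighbor of $c$. The choice of $n$ does not matter, because $e_{n+c}=e_ce_n$. For polynomial $f$ this is an automorphism of $K$, since it differs from $F_f$ by automorphisms of $\Gamma$. The general case follows by taking quotients.

The Farey relations give $e_ce_ne_{c^+}=e_n$. Hence $M_{c,f}$ fixes $e_{c^+}$ and sends $e_n$ to $e_nf(e_{c^+}^{-1})$. The upper neighbor $n'=c^+-n$ of $c^+$ satisfies $e_{n'}=e_n^{-1}e_{c^+}$, so $e_{n'}$ is sent to $f(e_{c^+}^{-1})^{-1}e_{n'}$. Thus
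\[
M_{c,f}=M_{c^+,\,1/f(1/z)} .
\]
The operation $f\mapsto 1/f(1/z)$ is an involution, and $1/P(1/z)=p^{-1}z^r/\bar P(z)$. This gives the formulas for all $c$, since the lower neighbors of $c$ are the upper neighbors of $c^-$. The element $C^{-1}=e_{c^-}e_c$ is fixed because both of its factors are.
\end{proof}

\begin{proof}[Proof of Lemma \ref{star}]
Let $(a,b)$ be a basis of $\Gamma$, and order the letters by $a<b<a^{-1}<b^{-1}$. To a word $W_1\cdots W_\ell$, not necessarily reduced, assign the number
\[
\#\{i:W_i^{-1}<W_{i+1}\}-\#\{i:W_i\in\{a^{-1},b^{-1}\}\}.
\]
On reduced words this is $\rho_{a,b}$. It is superadditive under concatenation. It does not decrease when $\alpha\gamma\gamma^{-1}\beta$ is replaced by $\alpha\beta$, because
\[
[\alpha^{-1}<\gamma]+[\gamma<\beta]-1\le[\alpha^{-1}<\beta],
\]
and the same is true for a cancellation at either end of the word. Hence $\rho(gg')\ge\rho(g)+\rho(g')$. It follows that $(g_1*g_2)*g_3$ and $g_1*(g_2*g_3)$ both equal $g_1g_2g_3$ if $\rho(g_1g_2g_3)=\sum\rho(g_i)$, and both vanish otherwise.

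Write a reduced word as
\[
g=b^{m_0}a^{\varepsilon_1}b^{m_1}\cdots a^{\varepsilon_\ell}b^{m_\ell},\qquad \varepsilon_j=\pm1 .
\]
Put $\varepsilon_0=\varepsilon_{\ell+1}=0$ and $\delta_j=[\varepsilon_{j+1}=-1]-[\varepsilon_j=1]$. The substitution $a\mapsto af(b)^{-1}$, $b\mapsto b$ multiplies the block $b^{m_j}$ by $f(b)^{\delta_j}$. Call the \emph{orbit} of $g$ the set of words obtained by changing the exponents $m_j$ with $\delta_j\neq0$ arbitrarily. All these words are reduced.

A block with $\delta_j\ne0$ is of one of two kinds. Either it follows $a$ and is followed by $a$ or by nothing, or it precedes $a^{-1}$ and is not preceded by $a$. In both cases its total contribution to $\rho_{a,b}$ is $0$, whatever $m_j$ is. So $\rho_{a,b}$ is constant on orbits. In particular it is invariant under $a\mapsto ab$, $b\mapsto b$.

It is also invariant under $a\mapsto a$, $b\mapsto ab$. This substitution changes only the exponents $m$ in subwords $a^mb$ not preceded by $b^{-1}$, and in subwords $b^{-1}a^m$ not followed by $b$, where $a^m$ is a maximal and possibly empty block. The contribution of such a subword is $-1$ for a final $b^{-1}a^m$ and $0$ otherwise, whatever $m$ is.

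By \eqref{moves}, it follows that $\rho=\rho_{e_u,e_v}$ for every Farey pair $(u,v)$. Hence $\rho(e_w)=0$ for all $w$, and $\rho(e_{v^-}e_v)=1$ by \eqref{comm}. This gives the two product formulas.

Finally, take $b=e_v$, and $a=e_n$ for a lower neighbor $n$ of $v$. By Lemma \ref{Mform}, the series $M(g)$ is supported on the orbit of $g$, so all its words have the same $\rho$ as $g$. Now $M(g)M(g')=M(gg')$ consists of words with $\rho=\rho(gg')$, and $M(g)*M(g')$ is the part of this product with $\rho=\rho(g)+\rho(g')$. Thus $M(g)*M(g')=M(g*g')$.
\end{proof}

In the next two proofs \emph{all products are $*$-products} unless we say otherwise. We omit the symbol $*$, and we write $A$ for the algebra $(k\Gamma,*)$.

\begin{proof}[Proof of Lemma \ref{chain}]
If $(t,w)$ is a Farey pair, then $e_w=e_t^m\,e_{w-mt}$ for all $m\ge0$. Any $t<w$ are joined by a sequence of Farey pairs, so
\begin{equation}\label{div}
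e_w\in e_t^mA\quad(t<w,\ m\ge0),\qquad\text{and hence}\qquad e_ne_w=0\quad(n^+\le w).
\end{equation}
Let $J_t=\bigcup_{w>t}e_wA$. This is a nested union, so it is a right ideal, and $J_t\subset e_t^mA$ for all $m$. In the union we may restrict $w$ to the upper neighbors of $t$, which shows that $e_tJ_t\subset J_t$.

Call $F\in A$ \emph{$t$-pointed} if $F-e_t\in J_t$. For such an $F$,
\begin{equation}\label{pow}
F^m-e_t^m=\sum_{i=0}^{m-1}e_t^i\,(F-e_t)\,F^{m-1-i}\in J_t,\qquad\text{so}\qquad F^m\in e_t^mA .
\end{equation}
Suppose that $F-e_t\in e_wA$ with $w>t$. By \eqref{div}, every lower neighbor $n$ of $t$ satisfies
\begin{equation}\label{stab}
e_nF=e_{n+t}\qquad\text{provided that }n^+\le w .
\end{equation}
As $m$ grows, $(n-mt)^+$ decreases to $t$. Therefore
\[
E_n(F)=e_{n-mt}F^m
\]
is independent of $m$ for large $m$. By \eqref{pow}, both $E_n(F)-e_n$ and $E_n(F)F$ lie in $e_{n-mt}e_t^{m+1}A=e_{n+t}A$. Thus, for every polynomial $Q$ with $Q(0)=1$,
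\begin{equation}\label{gap}
E_n(F)\,Q(F)\in e_n+e_{n+t}A .
\end{equation}
In particular this element is $n$-pointed. By descending induction along a chain, each $X_t^u$ is $t$-pointed and \eqref{rec} does not depend on $m$.

Any two chains from $w$ to $u$ have a common refinement, obtained from each by repeatedly inserting the sum of two consecutive members. This is the standard fact about fans of smooth toric surfaces \cite[\S2.5]{F}. So insert $n+t$, which is not a ray, between $n$ and $t$. Let $F=X_t^u$, and let $H=E_n(F)P_t(F)$ be the old value at $n$. The value at $n+t$ is
\[
G=E_{n+t}(F)P_t(F)=HF,
\]
and the new value at $n$ is $E_n(G)$.

By \eqref{gap}, we have $G-e_{n+t}\in e_{n+2t}A$. For $m\ge2$ we also have $(n-m(n+t))^+\le n+2t$. By \eqref{stab}, $E_n(G)$ may therefore be computed with $m=1$, where $n-(n+t)=t^-$. For large $m$ we get
\[
E_n(G)=e_{t^-}G=e_{t^-}e_{n-mt}F^{m+1}P_t(F)=e_{n-(m+1)t}F^{m+1}P_t(F)=H .
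\]
So $X_w^u$ does not depend on the chain.

(a). If $u<w^+$, there are no rays in $(w,u]$, and the claim follows from $E_n(e_t)=e_n$. Otherwise use a chain that begins $w,n,w^+$. By \eqref{gap}, $G=X_n^u$ lies in $e_n+e_{n+w^+}A$. For $m\ge1$ we have $(w-mn)^+\le n+w^+$. By \eqref{stab}, $X_w^u=E_w(G)=e_w$.

(b), (c). Expand \eqref{rec} and use descending induction. One term is $e_{n-mt}e_t^m=e_n$. All the other terms are positive and have degrees as stated in (c). In particular $X_u^{u'}-e_u$ is positive. Since \eqref{rec} involves no subtraction, (b) follows by descending from $u$ to $w$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mut}]
A \emph{sector} is an interval $[c,c^+]$ in which $c$ has vector $\pm v$. On a sector, $d$ and $\mu$ are linear and $\mu$ preserves Farey pairs. Fix a sector $[c,c^+]$ and put
\[
\phi_w=\begin{cases}M(e_w)&\text{for }c^-\le w\le c,\\ p^{d(w)}e_{\mu(w)}&\text{for }c\le w\le c^+.\end{cases}
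\]
Both formulas give $\phi_c=e_c$. We first show that
\begin{equation}\label{glue}
\phi_n\phi_t=\phi_{n+t}\qquad\text{for all Farey pairs }(n,t)\text{ in }[c^-,c^+].
\end{equation}
For a pair inside one of the two sectors, this follows from Lemma \ref{star}. Suppose that $n<c<t$. Put $\alpha=\det(n,c)$ and $\beta=\det(c,t)$. We use induction on the \emph{weight} $\alpha+\beta$.

If $\alpha=\beta$, then $n+t=c$ and $\alpha=\beta=1$. We apply Lemma \ref{Mform} to the upper neighbor $n$ of $c^-$. The products in that lemma are also $*$-products, by the Farey relations. If $c$ has vector $-v$, then $\phi_n=P(e_{c^-})e_n$ and $\phi_t=e_t$. If $c$ has vector $v$, then $\phi_n=p^{-1}\bar P(e_{c^-})^{-1}e_{n-rc}$ and $\phi_t=p\,e_{t+rc}$. In both cases $\phi_n\phi_t=Q(e_{c^-})e_c$ for a power series $Q$ with $Q(0)=1$. This equals $e_c$, because $e_{c^-}e_c=0$.

If $\beta>\alpha$, then $c<n+t<t<n^+<c^+$, and
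\[
\phi_n\phi_t=\phi_n\phi_{n+t}\phi_{n^+}=\phi_{2n+t}\phi_{n^+}=\phi_{n+t}.
\]
Here $(n,n+t)$ has weight $\beta$. The pair $(2n+t,n^+)$ either lies in one sector or has weight $3\alpha-\beta<\alpha+\beta$.

If $\alpha>\beta$, then $c^-<t^-<n<n+t<c$, and
\[
\phi_n\phi_t=\phi_{t^-}\phi_{n+t}\phi_t=\phi_{t^-}\phi_{n+2t}=\phi_{n+t}.
\]
Here $(n+t,t)$ has weight $\alpha$. The pair $(t^-,n+2t)$ either lies in one sector or has weight $3\beta-\alpha<\alpha+\beta$. This proves \eqref{glue}.

Now choose a chain for $s$ from $w$ to $u$ that contains every direction in $[w,u]$ with vector $\pm v$. Its image under $\mu$ is a chain for $s'$. We prove the lemma by descending induction along the chain. It holds at $u$, because $M(e_u)=e_u$.

Let $n<t$ be consecutive members, lying in the sector $[c,c^+]$. Put $F=X_t^u$ and $F'=X'^{\,u}_{\mu(t)}$, and assume that $M(F)=p^{d(t)}F'$. Let $m$ be large.

\emph{Case 1: $t<c^+$.} Here $t^-<c$, so $n-mt$ lies in $[c^-,c]$ and $M(e_{n-mt})=\phi_{n-mt}$. By \eqref{pow} we can write $F'^m=e_{\mu(t)}^mH$ with $H\in A$. Using Lemma \ref{star} and \eqref{glue}, we get
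\[
M(E_n(F))=\phi_{n-mt}\,\phi_t^m\,H=\phi_nH=p^{d(n)}e_{\mu(n)}H=p^{d(n)}e_{\mu(n)-m\mu(t)}F'^m .
\]
Also $M(P_t(F))=P_t(p^{d(t)}F')=P'_{\mu(t)}(F')$. The product of these two identities is the assertion for $n$.

\emph{Case 2: $t=c^+$ has vector $-v$.} Here $M(F)=F'$ and $P'_t=\bar PP_t$. Also $d(n)=1$ and $\mu(n)=n-rt$. Write $P=\sum p_jz^j$. By Lemma \ref{Mform}, and then by \eqref{stab} applied to $F'$,
\[
M(e_{n-mt})=\sum_jp_je_{n-(m+j)t}=e_{n-(m+r)t}\sum_jp_jF'^{\,r-j}=p\,e_{\mu(n)-mt}\,\bar P(F').
\]
Multiplying on the right by $F'^mP_t(F')$ gives $M(X_n^u)=p\,X'^{\,u}_{\mu(n)}$.

\emph{Case 3: $t=c^+$ has vector $v$.} Here $M(F)=F'$ and $P_t=PP'_t$. Also $d(n)=0$ and $\mu(n)=n$. By \eqref{stab},
\[
e_{n-mt}P(F)=\sum_jp_je_{n-(m-j)t}.
\]
This is the ordinary product of $e_{n-mt}$ and $P(e_t)$, so $M$ sends it to $e_{n-mt}$ by Lemma \ref{Mform}. Therefore $M(X_n^u)=e_{n-mt}F'^mP'_t(F')=X'^{\,u}_n$.
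\end{proof}

From here on, products are ordinary again.

\begin{proof}[Proof of Lemma \ref{rankone}]
(a). Take $b=e_v$, and $a=e_n$ for a lower neighbor $n$ of $v$. We use the orbits from the proof of Lemma \ref{star}. The span of the orbit of $g$ is a ring of Laurent polynomials in commuting variables $z_j$, one for each $j$ with $\delta_j\ne0$, and $M$ acts on it as multiplication by $\prod P(z_j)^{\delta_j}$. Different orbits are disjoint. Since $M(f)$ is Laurent, the component of $f$ on this orbit is divisible by $\prod_{\delta_j=-1}P(z_j)$. If $\nu$ is the number of these factors, then $f$ contains a word of height at least $h(\deg g)+r\nu$.

It remains to see that $\nu\ge\nu_v(g)$. The number $\nu$ counts the letters $a$ in $g$ that do not begin a subword $ab^ma^{-1}$. So $g$ is a product of $\nu$ factors $a=e_n$ and of factors
\[
b=e_v,\quad b^{-1}=Ce_{v^-},\quad a^{-1}=Ce_{n^-},\quad ab^{-1}a^{-1}=e_{v^-},\quad aba^{-1}=Ce_{v^{--}} .
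\]
We have $\det(n,v)=1$, and the other directions $w$ in this list have $\det(w,v)\le0$. The inequality follows from Lemma \ref{words}.

(b). Consider the seed $((v,P))$. If $\det(w,v)\le0$, then $X_w=e_w$. If $\det(w,v)>0$, then Theorem \ref{main}(a) and (b) give $X_w=M^{-1}(e_w)$. In that case $w$ lies between a direction $c$ with vector $v$ and a lower neighbor $n$ of $c$. So $e_w$ is a product of copies of $e_c$ and of $\det(w,v)$ copies of $e_n$, and $M^{-1}$ replaces each $e_n$ by $e_nP(e_c)$.

It follows that $g$ is the only word of minimal height in $X_g$, and that no word of $X_g$ has height above $h(\deg g)+r\nu_v(g)$. Choose a word $g$ of minimal height in $f$, and cancel it by subtracting a multiple of $X_g$. The difference still has a Laurent image under $M$. By (a), the maximal height does not increase. The minimal height increases after finitely many such steps, so the process ends with $0$.
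\end{proof}

\end{document}
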